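\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bp}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\re}{Re}
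\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\title{On the Singular Vectors and Eigenvectors of Log-Concave Random Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider rectangular and self-adjoint random matrices with an arbitrary isotropic log-concave law. No independence, symmetry or smoothness is assumed. We prove that: (1) almost all singular vectors, respectively eigenvectors, are close to Gaussian vectors in the Wasserstein distance on the whole $n$-dimensional space; (2) the basis they form is asymptotically Haar distributed inside spectral windows of any size $o(n)$, and in particular is delocalized and quantum ergodic; (3) every limiting spectral distribution is absolutely continuous.
\end{abstract}

\section{Introduction}

An $N\times n$ matrix $A$ with $N\ge n$ has an orthonormal basis of right singular vectors, and a self-adjoint matrix has an orthonormal basis of eigenvectors. For a standard Gaussian matrix this basis is Haar distributed. A central problem in random matrix theory, going back to Berry's random wave conjecture \cite{Berry}, is to decide how much of this survives without rotation invariance. For independent entries the answer is well developed: eigenvectors are delocalized \cite{ESY,RV}, they are quantum ergodic \cite{BY,CES}, and their low-dimensional projections are Gaussian \cite{KY,TV,BY}. Delocalization is also known when the correlations between entries decay \cite{EKS}.

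Klartag's central limit theorem \cite{Kl} shows that convexity alone can produce Gaussian behavior. The solutions of the slicing problem \cite{KL} and of the Kannan--Lov\'asz--Simonovits problem \cite{BKL,BK} point the same way. It is natural to ask whether convexity alone also produces Gaussian eigenvectors.

A random vector is \emph{log-concave} if it has a density $e^{-V}$ with $V$ convex (the value $+\infty$ is allowed). It is \emph{isotropic} if it is centered and has identity covariance. Livshyts, Fernandez and Mui \cite{LFM} studied matrices which are isotropic and log-concave as a whole. They obtained lower tail estimates for the smallest singular value of tall matrices, of square unconditional matrices, and of matrices with independent columns. Finer spectral results for log-concave matrices have used independent columns \cite{PP,ALPT,BX,MM} or unconditionality \cite{AC}. In the general class even the limiting spectral distribution is not universal \cite{AC}, and no Dyson equation is available. We know of no earlier result on eigenvectors for this class.

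We treat two ensembles:
\begin{itemize}
\item[(R)] $A$ is a real $N\times n$ isotropic log-concave matrix with $n\le N\le\Lambda n$, where $\Lambda$ is fixed. Then $\lambda_1\le\dots\le\lambda_n$ are the singular values of $A/\sqrt n$, and $u_1,\dots,u_n$ are its right singular vectors.
\item[(S)] $A$ is isotropic and log-concave in the space of real symmetric, or complex Hermitian, $n\times n$ matrices with the Hilbert--Schmidt norm. Then $\lambda_1\le\dots\le\lambda_n$ and $u_1,\dots,u_n$ are the eigenvalues and eigenvectors of $A/\sqrt n$.
\end{itemize}
The $u_i$ are unit vectors in $\F^n$, where $\F=\R$ or $\mathbb C$, with independent uniform signs or phases. They are the columns of a matrix $U$. We write $W_p$ for the Wasserstein distance, taken with respect to the Euclidean norm for vectors and the Hilbert--Schmidt norm for bases. In the following statements, all constants, and the meaning of ``large $n$'', depend only on $\eps$ and $\Lambda$.

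Our first result is a central limit theorem. It concerns all $n$ coordinates of a vector at once.

\begin{thm}\label{thm:clt}
Let $g_i$ be the centered Gaussian vector with the same covariance as $u_i$. For every $\eps>0$ and all large $n$,
\[
\frac1n\sum_{i=1}^n W_2^2(u_i,g_i)\le\eps .
\]
\end{thm}

It follows from a statement about the joint law of all the vectors. Cut $[n]=\{1,\dots,n\}$ into consecutive blocks of length $k$, the last one possibly shorter. Let $R_k$ be the corresponding block-diagonal matrix with independent Haar distributed orthogonal (or unitary) blocks, independent of $U$.

\begin{thm}\label{thm:haar}
For every $\eps>0$ there is $c>0$ such that, for all large $n$ and all $k\le cn$,
\[
W_2^2(U,UR_k)\le\eps n .
\]
\end{thm}

Quantum ergodicity and delocalization are consequences.

\begin{cor}\label{cor}
For every $\eps>0$ there is $\delta>0$ such that, for all large $n$ and all $1$-Lipschitz functions $\Psi_i:\F^n\to\R$,
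\[
\frac1n\sum_{i=1}^n\Var\Psi_i(u_i)\le\eps,
\qquad
\frac1n\sum_{i=1}^n\E\max_{|J|\le\delta n}\sum_{j\in J}|u_i(j)|^2\le\eps .
\]
\end{cor}

Our last result, which is needed for the others, says that the spectrum does not cluster on any scale down to $1/n$.

\begin{thm}\label{thm:ac}
For every $\eps>0$ there is $L$ such that, for all large $n$,
\[
\E\,\#\big\{i:\ \#\{j:|\lambda_j-\lambda_i|\le 1/n\}>L\big\}\le\eps n .
\]
Consequently, every limit point of $\E\frac1n\sum_i\delta_{\lambda_i}$ is absolutely continuous.
\end{thm}

If the law of $A$ is unchanged by signed permutations of the basis of $\F^n$, then $u_i$ has covariance $I/n$, and Theorem \ref{thm:clt} says that almost every $u_i$ is nearly uniform on the sphere. In contrast with the results for independent entries, our statements are averaged over $i$ and come without a rate. In particular, they say nothing about the extreme singular vectors.

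The proof combines entropy with convexity. By the slicing theorem, the relative entropy of the matrix with respect to a Gaussian one is $O(n^2)$. This is not enough by itself, since $U$ can be confined near the identity at the same cost. Convexity adds that the gradient $\nabla V$, however large, carries little information about the matrix. We first deduce Theorem \ref{thm:ac} from this. Next we show that an observable carrying little information is almost scalar on narrow spectral windows. Thus the directions in which $V$ is strongly curved are almost orthogonal to the rotations of such windows. We then find a scale on which these rotations almost preserve the law.

The obstacle identified in \cite{LFM} is that conditioning destroys isotropy. We therefore work in a larger class, defined by the entropy bound, which is stable under the conditionings we use. Two ideas are borrowed. The martingale in Section 5 is that of Eldan's stochastic localization \cite{Eldan}. Deducing absolute continuity from control of a score follows Voiculescu's work on free Fisher information \cite{Voi}, although here the score is only bounded outside a subspace of small dimension. Entropy was used in a different way to obtain Gaussian eigenvectors of random regular graphs in \cite{BS}.

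Section 2 collects the tools. Section 3 proves Theorem \ref{thm:ac}. Sections 4 and 5 carry out the next two steps above, and Section 6 completes the proofs.

\section{Preliminaries}

Put $\beta=1$ if $\F=\R$ and $\beta=2$ if $\F=\mathbb C$. Let $\cV$ be the real space of self-adjoint $n\times n$ matrices, and $d=\dim\cV$. We use
\[
\ip XY=n\re\tr X^*Y,\qquad \|X\|_q=\Big(\frac1n\tr (X^*X)^{q/2}\Big)^{1/q},\qquad |X|=\ip XX^{1/2}=n\|X\|_2 .
\]
Gradients, volumes and support functions $h_K$ on $\cV$ refer to this inner product. The letters $G,G'$ denote standard Gaussian vectors of $\cV$, independent of everything introduced before them, and $\gamma$ is their law. Thus $\|G\|_{op}$ has bounded moments and is at most $3$ with probability tending to one. We write $\Ent$, $\KL$ and $I(\,\cdot\,;\cdot\,)$ for differential entropy, relative entropy and mutual information. Also, $\ad_HX=[H,X]$, $P_J=\sum_{i\in J}u_iu_i^*$, and $f[x,y]=(f(x)-f(y))/(x-y)$, with $f[x,x]=f'(x)$.

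\begin{thm}[\cite{KL} and \cite{BKL}]\label{thm:tools}
An isotropic log-concave vector $X\in\R^m$ has density at most $C^m$. It satisfies $\Var f(X)\le C\,\E|\nabla f(X)|^2$ for all locally Lipschitz $f$.
\end{thm}

We use two standard inequalities. For probability measures $\nu,\nu'$ and an event $\mathcal E$,
\begin{equation}\label{eq:ent}
\nu(\mathcal E)\,\log\frac1{\nu'(\mathcal E)}\le\KL(\nu\|\nu')+1 .
\end{equation}
If $\nu'$ is $t$-strongly log-concave on a Euclidean space, Talagrand's inequality reads
\begin{equation}\label{eq:tal}
W_2^2(\nu,\nu')\le\tfrac2t\KL(\nu\|\nu').
\end{equation}

\begin{definition}
A random matrix $H\in\cV$ is \emph{admissible}, with constant $C_0$, if it is log-concave and $\KL(H\|G)\le C_0n^2$.
\end{definition}

From now on, constants $c,C$ may depend on $C_0$ and may change from line to line. Up to the value of the constant, the entropy condition is equivalent to $\E|H|^2\le Cn^2$ and $\Ent(H)\ge-Cn^2$.

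\begin{lem}\label{lem:reduce}
It suffices to prove Theorems \ref{thm:haar} and \ref{thm:ac} for the eigenvectors and eigenvalues of admissible $1$-strongly log-concave matrices.
\end{lem}

\begin{proof}
Both estimates pass to mixtures. By Markov's inequality we may therefore condition, provided that the conditional laws are log-concave with mean relative entropy $O(n^2)$.

In case (S), $H=A/\sqrt n$ is admissible by Theorem \ref{thm:tools}. In case (R), write the polar decomposition $A/\sqrt n=OH$ with $H\succeq0$. Its Jacobian is proportional to
\[
\mathcal J(H)=\det(H)^{N-n}\prod_{i<j}(\lambda_i+\lambda_j).
\]
The last product is the determinant of a positive operator depending linearly on $H$. So $\mathcal J$ is log-concave, and hence so is the law of $H$ given $O$. For Gaussian $A$ this law has density proportional to $\mathcal J(H)e^{-|H|^2/2}$. That function is at most $e^{Cn^2}$, and it is at least $e^{-Cn^2}$ on $\{I\preceq H\preceq7I\}$, a set of volume at least $1/2$. The normalized density is thus at most $e^{Cn^2}$. Theorem \ref{thm:tools} and the chain rule give $\Ent(H\mid O)\ge-Cn^2$, while $\E|H|^2=Nn$.

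Finally, an admissible $H$ is $1$-strongly log-concave given $H+G$. This conditioning increases the mean relative entropy by $I(H;H+G)\le Cn^2$.
\end{proof}

Let $H$ be admissible with density $e^{-V}$. A ball of radius $Cn$ has volume at most $e^{C'n^2}$. So for suitable $C,C'$ the convex body
\begin{equation}\label{eq:K}
K(H)=\{x:\ |x|\le Cn,\ V(x)\le C'n^2\}
\end{equation}
contains $H$ with probability at least $9/10$. By \eqref{eq:ent}, $\gamma(K(H))\ge e^{-Cn^2}$.

Let $H_t=H+B_t$, where $B_t$ is a Brownian motion in $\cV$ and $0<t\le1$. These matrices are uniformly admissible. Their densities $e^{-V_t}$ are smooth, with $0\preceq\nabla^2V_t\preceq1/t$. The score $\xi_t=\nabla V_t(H_t)$ is centered, satisfies $\E|\xi_t|^2\le d/t$, and equals $\E[\xi_s\mid H_t]$ for $s<t$. Convexity gives $\ip{\xi_t}x\le V_t(x)-V_t(H_t)+\ip{\xi_t}{H_t}$, and $\E\ip{\xi_t}{H_t}=d$. Therefore
\begin{equation}\label{eq:polar}
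\E\,h_{K(H_t)}(\xi_t)\le Cn^2 .
\end{equation}
The next lemma turns such a bound into a bound on information.

\begin{lem}\label{lem:sant}
Let $K\subset\cV$ be a convex body and $\zeta$ a centered square integrable random matrix. Put $\mathcal I=\E h_K(\zeta)-\log\gamma(K)$ and $\Phi(\theta)=\max_{x\in K}(\ip\theta x-|x|^2/2)$. Then
\[
I(\zeta;\zeta+G)\le\mathcal I,\qquad 0\preceq\nabla^2\Phi\preceq\mathrm{Id},\qquad
\E\tr\big(\mathrm{Id}-\nabla^2\Phi(\zeta+G)\big)\le\sqrt{2d\,\mathcal I}.
\]
\end{lem}

\begin{proof}
The functional Santal\'o inequality \cite{AKM} states that $\int e^{-\phi}\int e^{-\phi^*}\le(2\pi)^d$ when $e^{-\phi}$ has barycenter zero. If $b$ is the barycenter of $\gamma|_K$, it gives $\int e^{-\Phi(\theta)+\ip b\theta}d\theta\le(2\pi)^{d/2}/\gamma(K)$. The matrix $\theta=\zeta+G$ is centered, and $\Phi(\theta)\le h_K(\zeta)+|G|^2/2$. Gibbs' inequality now yields $\Ent(\theta)\le\Ent(G)+\mathcal I$, which is the first claim.

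The map $\nabla\Phi$ is the nearest point projection onto $K$, which gives the second claim. For $x=\nabla\Phi(\theta)$ we have $|G-x|^2=|G|^2-2\Phi(\theta)+2\ip\zeta x$. By Jensen's inequality, $2\E\Phi(\theta)\ge2\E\Phi(G)=d-\E\dist^2(G,K)$. By \eqref{eq:tal}, $\E\dist^2(G,K)\le-2\log\gamma(K)$. Hence $\E|G-x|^2\le2\mathcal I$. The expected trace in the third claim equals $\E\ip G{G-x}$ by Gaussian integration by parts.
\end{proof}

Call $X\in\cV$ \emph{$p$-spread} if, for every $b\in\R$, at least $pn$ of its eigenvalues are at distance at least $p$ from $b$. A spread matrix which carries little information about $H$ cannot have a vanishing block in the eigenbasis of $H$.

\begin{lem}\label{lem:spread}
For $p\in(0,1/4)$ and $C_1>0$ there is $c>0$ such that the following hold for admissible $H$ and large $n$.
\begin{enumerate}
\item[(a)] With probability at least $1-p$, no interval of length $c$ contains $pn$ eigenvalues of $H$.
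\item[(b)] Let $\theta\in\cV$ be random with $I(\theta;H)\le C_1n^2$. Let $J_1,J_2\subset[n]$ be disjoint sets of size at least $pn$. Then
\[
\bp\big(\theta\text{ is $p$-spread and }\|P_{J_2}\theta P_{J_1}\|_1\le c\big)\le p .
\]
\end{enumerate}
\end{lem}

\begin{proof}
In this proof $C$ may depend on $p$. By \eqref{eq:ent}, it is enough to bound the bad probabilities by $(Cc)^{c_pn^2}$ when $H=G$ and $\theta=X$ is a fixed $p$-spread matrix. For (a), use the Gaussian eigenvalue density, whose normalization is at least $e^{-Cn^2}$. Bound the factors $|\lambda_i-\lambda_j|$ inside the cluster by $c$, and the others by $(1+|\lambda_i|)(1+|\lambda_j|)$.

For (b), shrink $J_1,J_2$ to size $k=\lfloor pn/4\rfloor$. Generate the corresponding eigenvectors by the Gram--Schmidt process from $n\times k$ matrices $\Gamma=(g_1,\dots,g_k)$ and $\Gamma'$ with independent Gaussian entries of variance $1/n$. The output is independent of $\|(\Gamma,\Gamma')\|_{op}$. At the cost of a factor $2$ we may thus work on the event that this norm is at most $C$. Let $M$ be $X\Gamma$ projected onto the orthogonal complement of the range of $\Gamma$. The bad event then implies $\|\Gamma'^*M\|_1\le Cc$.

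Let $Q$ be the projection onto the orthogonal complement of $\{g_j,Xg_j\}_{j<i}$. Put $v_i=|Qg_i|\min_{b\in\F}|Q(X-b)g_i|$, with Euclidean norms. If $b_0$ is a median eigenvalue of $X$, then $Q(X-b)$ has $k$ singular values that are at least $\max(p,|b-b_0|)$. A union bound over $b$ in a grid of mesh $\eta\le1$ gives
\[
\bp\big(v_i\le\eta^2,\ |g_i|\le C\ \big|\ g_1,\dots,g_{i-1}\big)\le(C\eta)^{k/2}.
\]
So the conditional mean of $v_i^{-k/8}\mathbf 1_{|g_i|\le C}$ is at most $C^k$. Since $\prod v_i^2=\det(\Gamma^*\Gamma)\det(M^*M)$, we have $\det(M^*M)\ge c^k$ on our event, except with probability $C^{k^2}c^{k^2/16}$.

Given such a $\Gamma$, the $k\times k$ matrix $\Gamma'^*M$ has density at most $(C\sqrt{n/c})^{\beta k^2}$ with respect to Lebesgue measure on its entries. By Urysohn's inequality, the set $\{\|\cdot\|_1\le Cc\}$ has volume at most $(Cc/\sqrt n)^{\beta k^2}$. The product is $(C\sqrt c)^{\beta k^2}$.
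\end{proof}

\section{Absolute continuity of the spectrum}

Let $H$ be admissible. Replacing it by $H_t$ and letting $t\to0$ at fixed $n$, we may assume that it has a smooth score $\xi$ satisfying \eqref{eq:polar}.

Let $\hat\lambda_i=\lambda_i+\eta_i/n$, where the $\eta_i$ are independent with density $(1-|x|)_+$. A \emph{rule} is a random set $S\subset[n]$ whose conditional law given $(H,\hat\lambda)$ has the form $p(S\mid\lambda,\hat\lambda)$, with
\[
\sum_S|p(S\mid\lambda,\hat\lambda)-p(S\mid\lambda',\hat\lambda)|\le n\sum_i|\lambda_i-\lambda_i'| .
\]
For $i\in S$ put
\[
F_i^S=\frac1n\sum_{j\notin S}\frac1{\lambda_i-\lambda_j}.
\]
We show that no rule selects many eigenvalues on which this force is large. We then show that a clustered spectrum would provide such a rule.

\begin{prop}\label{prop:rule}
For every $q>0$ there is $T_q$ such that, for $T\ge T_q$, large $n$ and every rule,
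\[
\E\,\frac1n\sum_{i\in S}\min(F_i^S,T)\le qT .
\]
\end{prop}

\begin{proof}
It suffices to obtain the bound $CqT$ for small $q$. By Lemma \ref{lem:spread}(a), the event $\mathcal E=\{\hat\lambda_{\lceil2qn\rceil}-\hat\lambda_{\lceil qn\rceil}\ge3c_q\}$ has probability at least $1-q$ for some $c_q>0$. On $\mathcal E$, choose $E$ uniformly in $\hat\lambda_{\lceil qn\rceil}+[c_q,2c_q]$, and put $S_0=\{i:\lambda_i<E\}$ and $S_1=S\setminus S_0$. Then $qn\le|S_0|\le2qn$. Off $\mathcal E$, put $S_0=S_1=\emptyset$. Write $P_a=P_{S_a}$ and
\[
\cF=\sigma(\hat\lambda,S_0,S_1,P_0,P_1),\qquad\zeta=\E[\xi\mid\cF].
\]
Let $w$ be the conditional density of $(\hat\lambda,S_0,S_1)$ given $\lambda$. It is Lipschitz in $\lambda$, and $\E|\partial_{\lambda_i}\log w|\le Cn$.

Given $\cF$, the matrix $H$ is block-diagonal, with blocks corresponding to $S_0$, $S_1$ and the remaining indices. By Weyl's integration formula, its density in that linear space is proportional to $e^{-V}w\prod|\lambda_i-\lambda_j|^\beta$, where the product is over pairs in different blocks. This holds on the region where the eigenvalues of the blocks are ordered as $S_0,S_1$ prescribe. The density vanishes on the boundary of the region, so its gradient integrates to zero. That is,
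\begin{equation}\label{eq:block}
P_a\zeta P_a=\E\Big[\sum_{i\in S_a}\Big(\beta F_i^{S_a}+\frac1n\partial_{\lambda_i}\log w\Big)u_iu_i^*\ \Big|\ \cF\Big],\qquad a=0,1 .
\end{equation}

The point $E$ separates $\lambda_i$ from $\lambda_j$ with probability at most $|\lambda_i-\lambda_j|/c_q$. Hence $\E\|P_0\zeta P_0\|_1\le C_q$. By \eqref{eq:polar}, Jensen's inequality and Lemma \ref{lem:sant}, $I(\zeta+G;H)\le Cn^2$. Apply Lemma \ref{lem:spread}(b) to $(\zeta+G)/\sqrt T$, with $p=q/4$ and $J_1,J_2\subset[1,qn]$. For large $T$, with probability at least $1-Cq$, all but $pn$ eigenvalues of $\zeta+G$ lie within $\sqrt T$ of some $b$. Compressing to the range of $P_0$ shows that $|b|\le2\sqrt T$. So, with probability at least $1-Cq$, the matrix $\zeta$ has at most $pn$ eigenvalues above $4\sqrt T$.

Let $Z=\E[\sum_{i\in S_1}\min(F_i^S,T)u_iu_i^*\mid\cF]$, so that $Z\preceq T$. For $i\in S_1$ we have $F_i^{S_1}\ge F_i^S$. By \eqref{eq:block}, $\beta Z\preceq P_1\zeta P_1+Z'$ with $\E\|Z'\|_1\le C$. On the good event, use this on a subspace of codimension at most $pn$ where $P_1\zeta P_1\preceq4\sqrt T$. Use $Z\preceq T$ on its orthogonal complement, and also on the bad event. We get $\E\frac1n\tr Z\le4\sqrt T+C+CqT$. Restoring the indices of $S\setminus S_1$ adds at most $3qT$.
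\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
Fix a small $\eps$, and take $L$ large in terms of $\eps$. Let $\mu=\frac1n\sum\delta_{\lambda_i}$ and $m(z)=\int(x-z)^{-1}d\mu(x)$. Define $\hat m$ in the same way from $\hat\lambda$. For $\im z\ge100/n$ we have $|m-\hat m|\le|\hat m|/50$. Define the $\frac12$-Lipschitz function
\[
r(x)=\max\Big(\frac{100}n,\ \sup\Big\{\im z-\tfrac12|x-\re z|:\ \im z\ge\frac{100}n,\ |\hat m(z)|\ge L\Big\}\Big).
\]
It depends only on $\hat\lambda$. For $y\ge r(x)$ we have $|\hat m(x+\ii y)|\le L$, and so
\begin{equation}\label{eq:growth}
\mu([x-y,x+y])\le3Ly\qquad\text{for }y\ge r(x).
\end{equation}
It suffices to prove that $\E\,\mu\{r>200/n\}\le C\sqrt\eps$.

Let $\varphi'=1/r$. Call two indices \emph{near} if $|\varphi(\lambda_i)-\varphi(\lambda_j)|\le1$, and \emph{close} if this quantity is at most $\eps$. For near pairs it is comparable to $|\lambda_i-\lambda_j|/r(\lambda_i)$. By \eqref{eq:growth}, each $i$ has at most $CLn\,r(\lambda_i)$ near indices. We apply Proposition \ref{prop:rule} with $q=\eps^2$ and $T=C_2L/\eps$, where $C_2$ is a large constant.

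\emph{Step 1: far pairs.} Let $F_i^{\rm far}$ be the part of $F_i^S$ coming from indices that are not near $i$. We claim that, for every set $S$,
\begin{equation}\label{eq:far}
\frac1n\sum_{i\in S}|F_i^{\rm far}|^2\le CL^2 .
\end{equation}
Spread the mass of each $\lambda_j$ uniformly over the interval of radius $r(\lambda_j)$ around it. Let $\tilde\mu$ be the resulting density, and $\tilde\nu\le\tilde\mu$ the part coming from $j\notin S$. By \eqref{eq:growth}, $\tilde\mu\le CL$. For $|x-\lambda_i|\le r(\lambda_i)$, a comparison of kernels using \eqref{eq:growth} gives
\[
|F_i^{\rm far}|\le\sup_{y>0}\Big|\int_{|x-x'|>y}\frac{\tilde\nu(x')\,dx'}{x-x'}\Big|+C\int\frac{r(x')\,d\mu(x')}{(x-x')^2+r(x')^2}+CL .
\]
The first term is a maximal Hilbert transform, so its $L^2(dx)$ norm is at most $C\|\tilde\mu\|_{L^2}\le C\sqrt L$. The second obeys the same bound, by duality and the Hardy--Littlewood maximal inequality. Square, and average over $x$ and $i$. Since $\tilde\mu\le CL$, this proves \eqref{eq:far}.

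\emph{Step 2: close pairs are rare.} Let $k_i$ be the number of $j<i$ close to $i$, and put
\[
\omega=\E\,\frac1n\sum_i\frac{k_i}{Ln\,r(\lambda_i)} .
\]
Group the indices into cells by the value of $\lfloor\varphi(\lambda_i)+u\rfloor$, with $u$ uniform in $[0,1]$. In each cell choose an index uniformly, and put it into $S$ together with all larger indices of the cell. This is a rule.

A close pair $j<i$ has $j\notin S$ and $i\in S$ with probability at least $c(i-j)/(Ln\,r(\lambda_i))$. It then contributes at least $c/(n\eps\,r(\lambda_i))$ to $F_i^S$, and for each $i$ these lower bounds add up to at most $T$. A near pair contributes negatively only if it is split between two cells, which has probability at most $C|\lambda_i-\lambda_j|/r(\lambda_i)$. Together with \eqref{eq:far} and Jensen's inequality, this gives
\[
cL\omega^2/\eps-CL\le\E\frac1n\sum_{i\in S}\min(F_i^S,T)\le C\eps L .
\]
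Hence $\omega\le C\sqrt\eps$.

\emph{Step 3: the mean force is small.} Let $\mathcal N$ be the supremum of
\[
\mathcal L(f)=\E\Big[\iint f[x,y]\,d\mu(x)\,d\mu(y)\ \Big|\ \hat\lambda\Big]
\]
over $f\in C^1_0(\R)$ with $|f|\le1/2$ and $|f'|\le1/r$. Choose such an $f$, measurably in $\hat\lambda$, with $\mathcal L(f)\ge\mathcal N/2$. Then $S=\{i:f(\lambda_i)>u\}$, with $u$ uniform in $[-\frac12,\frac12]$, is a rule, and
\[
\E\frac1n\sum_{i\in S}F_i^S=\E\frac1{n^2}\sum_{j<i}f[\lambda_i,\lambda_j]\ge\tfrac14\E\mathcal N-1 .
\]
Near pairs that are not close contribute at most $CL/\eps\le T/2$ to $F_i^S$. The contribution of close pairs has mean absolute value at most $CL\omega$ after averaging over $i$. By \eqref{eq:far}, truncation at $T$ therefore lowers the left side by at most $CL\omega+CL^2/T$. Proposition \ref{prop:rule} gives $\E\mathcal N\le C\sqrt\eps L$.

\emph{Step 4: conclusion.} By the Hahn--Banach theorem, $\mathcal L(f)=\int f\,d\sigma+\int rf'\,d\sigma'$ for signed measures with $\|\sigma\|+\|\sigma'\|\le2\mathcal N$. Let $\Omega=\{r>100/n\}$. For $x\in\Omega$ let $z$ attain the supremum defining $r(x)$. Then $|x-\re z|\le2\im z$ and $\im z=r(\re z)$, and $|\E[m(z)^2\mid\hat\lambda]|\ge L^2/2$. Taking $f(y)=(y-z)^{-1}$ we obtain
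\[
\frac{L^2}2\le\Big|\int\frac{d\sigma(y)}{y-z}\Big|+C\int\frac{r(y)\,d|\sigma'|(y)}{(x-y)^2+r(y)^2}.
\]
The nontangential maximal function of the Cauchy transform of $\sigma$ exceeds $a$ on a set of measure at most $C\|\sigma\|/a$ \cite[Ch.~III]{Gar}. The last term has $dx$-integral at most $C\|\sigma'\|$. So $\Omega$ has Lebesgue measure at most $C\mathcal N/L^2$.

If $r(x)>200/n$, then $[x-r(x),x+r(x)]\subset\Omega$. Cover $\{r>200/n\}$ by such intervals with bounded overlap. By \eqref{eq:growth}, $\mu\{r>200/n\}\le C\mathcal N/L$, as required.

Finally, with $\eps$ and $L$ as in the theorem, the unexceptional eigenvalues give mass at most $L(|J|+1/n)$ to any interval $J$. So the singular part of a limit point has mass at most $\eps$, for every $\eps$.
\end{proof}

\section{Observables of small complexity}

In this section and the next, $H=H_n$ is a sequence of uniformly admissible matrices whose empirical spectral measures converge in probability to a deterministic measure $\mu$. By Section 3, $\mu$ is absolutely continuous. We now write $m$ for its Stieltjes transform.

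We first compare the eigenvectors $u_j^t$ and eigenvalues $\lambda_j^t$ of $H_t$ with those of $H$. We use the following facts about the deformed semicircle law \cite{Pas,Bia1,Bia2}. The spectral measure of $H_t$ converges in probability to a measure $\mu_t$ with a continuous density. Its Stieltjes transform $m_t(z)$ is the unique solution of $w=m(z+\beta tw/2)$ in the upper half-plane, and it extends continuously to $\R$. For bounded continuous $f$,
\begin{equation}\label{eq:sub}
\frac1n\tr f(H)(H_t-z)^{-1}\to\int\frac{f(x)\,d\mu(x)}{x-z-\beta tm_t(z)/2}.
\end{equation}
These limits also hold along times $t_n\to t>0$. Let $\mathsf F$ and $\mathsf F_t$ be the distribution functions of $\mu$ and $\mu_t$.

\begin{lem}\label{lem:frame}
Let $\eps>0$.
\begin{enumerate}
\item[(a)] There is a set $\cG$ with $\mu(\cG)\ge1-\eps$ on which the boundary values $|m(E)|$ and $1/\im m(E)$ are bounded. As $t\to0$, uniformly for $E\in\cG$, we have $\mathsf F_t(E)-\mathsf F(E)=O(t)$ and, for every fixed $L$,
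\[
\sup\{|m_t(z)-m(E)|:\ \im z\ge0,\ |z-E|\le Lt\}\to0 .
\]
\item[(b)] There is $L$ such that, for all small $t$,
\[
\limsup_{n\to\infty}\E\frac1n\sum_{i,j}|u_i^*u_j^t|^2\,\mathbf 1\Big\{|\lambda_i-\lambda_j^t|+\frac{|i-j|}n>Lt\Big\}\le2\eps .
\]
\end{enumerate}
\end{lem}

\begin{proof}
For $\mu$-almost every $E$, the function $m$ has a finite nontangential limit with $\im m(E)>0$. For small $t$ and $|z-E|\le Lt$, the map $w\mapsto m(z+\beta tw/2)$ sends a given small disc around $m(E)$ into itself. So $m_t(z)$ lies in that disc. Integrating $\partial_tm_t=\frac\beta2m_t\partial_zm_t$ gives $\mathsf F_t(E)-\mathsf F(E)=\frac\beta{4\pi}\int_0^t\im\big(m_s(E)^2\big)ds$. Egorov's theorem completes (a).

By \eqref{eq:sub}, the measure $\frac1n\sum|u_i^*u_j^t|^2\delta_{(\lambda_i,\lambda^t_j)}$ converges to $\mu(dx)\pi_x(dy)$, where $\pi_x$ has Stieltjes transform $(x-z-\beta tm_t(z)/2)^{-1}$. Evaluating at $z=x+\ii L't$ gives $\pi_x\{|y-x|\ge L't\}=O(1/L')$ for $x\in\cG$. If $x\in\cG$ and $|y-x|\le L't$, then $\mathsf F_t(y)-\mathsf F(x)=O(t)$ by (a). Since $i/n=\mathsf F(\lambda_i)+o(1)$ and $j/n=\mathsf F_t(\lambda_j^t)+o(1)$, part (b) follows.
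\end{proof}

For a scale $\ell\in(0,1]$ define
\[
\cR_H^\pm Y=\ell\int_0^\infty e^{-\ell u}e^{\pm\ii uH}Ye^{\mp\ii uH}du=\ell(\ell\mp\ii\ad_H)^{-1}Y .
\]
These maps contract all Schatten norms. Write $\cR^\pm_H=\cS_H\pm\ii\cA_H$, where
\[
\cS_H=\frac{\ell^2}{\ell^2+\ad_H^2},\qquad\cA_H=\frac{\ell\,\ad_H}{\ell^2+\ad_H^2}.
\]
In the eigenbasis of $H$, the map $\cS_H$ keeps the entries with $|\lambda_i-\lambda_j|\lesssim\ell$.

\begin{prop}\label{prop:que}
For every $\eps>0$ there is $\delta>0$ such that the following holds for large $n$. Let $Y\in\cV$ be random, with $\|Y\|_{op}\le1$ and $I(Y;H)\le\delta n^2$. Then there are $\ell\ge\delta$ and a random subspace $\mathcal D\subset\cV$ of dimension at most $1/\delta$ such that
\[
\E\min_{D\in\mathcal D}\|\cS_HY-D\|_2^2\le\eps .
\]
The subspace is a function of $H$ and of new independent randomness.
\end{prop}

If the conclusion failed, a small random displacement of $H$ could be detected with the help of $Y$. The displacement would then increase the entropy by more than convexity permits.

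\begin{proof}
We choose small parameters $\sigma,\ell_0,\vartheta,\kappa,\delta$, in this order. The operators $\cA_H^2$ have a bounded sum over dyadic $\ell$. So among the first $C/\kappa^2$ dyadic scales below $\ell_0$ there is one with
\begin{equation}\label{eq:pigeon}
\E\|\cA_HY\|_2^2\le\kappa^2 .
\end{equation}
Fix it. Put $s=\vartheta\ell$ and $H_s=H+\sqrt s\,G$. By Lemma \ref{lem:frame}(b), the quantity $\Delta=\ell\int_0^\infty e^{-\ell u}\|e^{\ii uH}-e^{\ii uH_s}\|_2\,du$ has $\E\Delta^2$ as small as we like if $\vartheta$ is small and $n$ is large. The choice of $\vartheta$ does not depend on $\ell$. For every matrix $M$,
\begin{equation}\label{eq:close}
\|\cR^\pm_HM-\cR^\pm_{H_s}M\|_2\le2\Delta\|M\|_{op}.
\end{equation}

Cut the eigenvalues of $H_s$ into consecutive blocks of length $k=\lceil\vartheta^2\ell n\rceil$. Keep the full blocks of width at most $\vartheta\ell$. Let $Q_a$ be their spectral projections, $Q=\sum Q_a$, and $\mathcal D$ the span of the $Q_a$. Counting the wide blocks inside $[-\vartheta^{-1/3},\vartheta^{-1/3}]$ shows that $\E\|I-Q\|_2^2\le C\vartheta^{2/3}$. Let $\Gamma$ be an independent standard Gaussian vector in the space of skew-adjoint matrices, and put
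\[
T=\sqrt{n/k}\,\sum_aQ_a\Gamma Q_a,\qquad W=\cS_{H_s}Y,\qquad\Theta=[T,W]\in\cV .
\]
The norm $\|T\|_{op}$ has bounded moments. With $w_a=\tr(Q_aW)/k$, a second moment computation gives
\[
\E\|\Theta\|_2^2=\beta\,\E\Big\|QW-\sum_aw_aQ_a\Big\|_2^2+o(1).
\]
In view of \eqref{eq:close}, it suffices to derive a contradiction from $\E\|\Theta\|_2^2\ge\eps/8$.

Let $K=K(H)$. Since $\int_{2K}\vol(K\cap(x-K))\,dx=\vol(K)^2$, there is $b\in K$ such that the symmetric body $K_0=(K-b)\cap(b-K)$ has volume at least $2^{-d}\vol(K)$. Thus $\gamma(K_0)\ge e^{-Cn^2}$.

\emph{Step 1: $\E h_{K_0}(\Theta)\ge\sigma n^2$.} The matrix $\Theta$ has trace zero, and its operator norm has bounded moments. So for some $p=p(\eps)$ it is $2p$-spread with probability at least $4p$. Suppose the claim fails. By Lemma \ref{lem:sant}, the matrix $\theta=\Theta+\sigma G'$ has $I(\theta;H)\le Cn^2$, with $C$ independent of $\sigma$.

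We have $\|[H_s,W]\|_2\le\ell$ and $\|[H_s,T]\|_2\le\vartheta\ell\|T\|_2$. Hence $\E\|[H,\Theta]\|_2\le C\sqrt\ell$. Let $J_1,J_2$ be the lowest and highest quarters of $[n]$. By Lemma \ref{lem:spread}(a), with probability at least $1-p$,
\[
\|P_{J_2}\theta P_{J_1}\|_1\le C_p\|[H,\Theta]\|_2+\sigma\|G'\|_2 .
\]
For small $\sigma$ and $\ell_0$, this contradicts Lemma \ref{lem:spread}(b).

\emph{Step 2: a displacement which is hard to detect.} Let $Z$ be the point of least norm among the maximizers of $\ip\Theta\cdot$ on $K_0$. It is an odd function of $T$, and $\|Z\|_2\le C$. Put $\eta=\kappa\ell$ and
\[
X=H+\eta Z,\qquad X'=\frac{H+\eta(b+Z)}{1+\eta}.
\]
Since $b+Z\in K$, convexity gives $\E V(X')\le\E V(H)+C\eta n^2$. Moreover $\E\ip{X'-H}{H-H_s}=0$, because $Z$ is odd in $T$ and $G$ is independent of $H$. Apply Gibbs' inequality with the conditional density of $H$ given $H_s$, which is proportional to $\exp(-V(x)-|x-H_s|^2/2s)$. We get
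\[
\Ent(X\mid H_s)=\Ent(X'\mid H_s)+d\log(1+\eta)\le\Ent(H\mid H_s)+C(\eta+\eta^2/s)n^2 .
\]
Given $(H_s,Y)$, the matrices $T$ and $H$ are independent. Therefore
\[
I(T;X\mid H_s,Y)=\Ent(X\mid H_s,Y)-\Ent(H\mid H_s,Y)\le C(\eta+\eta^2/s+\delta)n^2 .
\]
We take $\kappa\le\vartheta$ and $\delta\le\kappa\ell$, so the right side is at most $C\kappa\ell n^2$. Given $(H_s,Y)$, the matrix $T$ is a centered Gaussian with covariance at most $n/k$. By \eqref{eq:tal},
\begin{equation}\label{eq:blind}
\E\big\|\E[T\mid X,H_s,Y]\big\|_2^2\le C\kappa/\vartheta^2 .
\end{equation}

\emph{Step 3: detecting it.} The resolvent identity reads
\[
\cR_X^\pm Y-\cR_H^\pm Y=\pm\ii\kappa\,\cR_H^\pm[Z,\cR_X^\pm Y].
\]
In particular $\|\cR_X^\pm Y-\cR_H^\pm Y\|_2\le C\kappa$. Then \eqref{eq:pigeon} gives $\E\|\cA_XY\|_2^2\le C\kappa^2$, and \eqref{eq:blind} gives
\[
\E\ip T{\cA_XY}\le C\kappa^{3/2}n^2/\vartheta .
\]
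On the other hand $\E\ip T{\cA_HY}=0$, so
\[
\E\ip T{\cA_XY}=\frac\kappa2\sum_\pm\E\ip{\cR_H^\mp T}{[Z,\cR_X^\pm Y]}.
\]
Replace $\cR_H^\mp T$ by $T$, and $\cR_X^\pm Y$ by $\cR_{H_s}^\pm Y$. By \eqref{eq:close} and the bound $\|\cR_{H_s}^\mp T-T\|_2\le\vartheta\|T\|_2$, the error is at most $C\kappa\big(\vartheta+\kappa+(\E\Delta^2)^{1/2}\big)n^2$. This is at most $\kappa\sigma n^2/2$ for small $\vartheta$. What remains is
\[
\kappa\,\E\ip T{[Z,W]}=\kappa\,\E\ip Z\Theta=\kappa\,\E h_{K_0}(\Theta)\ge\kappa\sigma n^2 .
\]
Thus $\sigma/2\le C\sqrt\kappa/\vartheta$, which is false for small $\kappa$.
\end{proof}

\section{A scale on which the potential is flat}

Passing to a subsequence, we assume in addition that $n^{-2}\Ent(H_t)$ converges for every rational $t\in(0,1]$. The limit is bounded and nondecreasing in $t$.

Write $\cH_t=\nabla^2V_t(H_t)$. For $D>0$, let $\Pi_t$ be the orthogonal projection of $\cV$ which, in the eigenbasis of $H_t$, keeps the entries with $|i-j|\le Dtn$ and $|\lambda_i^t-\lambda_j^t|\le Dt$. The trivial bound is $\tr(\Pi_t\cH_t)\le CDn^2$. We improve on it at some scale.

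\begin{prop}\label{prop:flat}
For all $D,\eps,t_0>0$ there is $t_1>0$ such that, for every large $n$, some $t\in[t_1,t_0]$ satisfies $\E\tr(\Pi_t\cH_t)\le\eps n^2$.
\end{prop}

We first record what Proposition \ref{prop:que} says about subspaces. Constants may now depend on $D$.

\begin{lem}\label{lem:sub}
For all $D,\eps>0$ there is $\delta>0$ such that the following holds for every $t_1>0$, large $n$ and $t\in[t_1,\delta]$. Let $\cB$ be a random orthogonal projection of $\cV$, built from $H_t$ and independent randomness. If $\E\tr\cB\le\delta n^2$ and $I(\cB;H_t)\le\delta n^2$, then $\E\tr(\Pi_t\cB)\le\eps tn^2$.
\end{lem}

\begin{proof}
Let $X=t^{-1/2}\Pi_tG$. In the eigenbasis of $H_t$, each row of $X$ has bounded total variance. So $\E\|X\|_4^4\le C$. Also $\E\|[H,X]\|_2\le C\sqrt t$. Put $Y'=\cB(X+\delta^{-1/4}G')$. Then
\[
\E\ip X{Y'}=t^{-1}\E\tr(\Pi_t\cB),\qquad\E\|Y'\|_2^2\le C,\qquad I(Y';H)\le C\sqrt\delta\,n^2 .
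\]
Let $LY$ be obtained from $Y'$ by truncating its eigenvalues to $[-L,L]$. By H\"older's inequality, $\E\ip X{Y'-LY}\le CL^{-1/2}n^2$.

For small $\delta$, Proposition \ref{prop:que} applies to $Y$ with any prescribed accuracy $\eps'$. The resulting subspace $\mathcal D$ has bounded dimension and is independent of $G$. So the projection of $X$ onto $\mathcal D$ has mean squared norm $O(1/t_1)=o(n^2)$. Since $\|X-\cS_HX\|_2\le\|[H,X]\|_2/\ell$, we get
\[
\E\ip XY\le\big(C\sqrt{\eps'}+C\sqrt t/\ell+o(1)\big)n^2 .
\]
Choose $L$, then $\eps'$, then $\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flat}]
Take $\delta$ from Lemma \ref{lem:sub}, and let $\delta'>0$ be small in terms of $\delta$. By monotonicity there is a rational $\sigma>0$ such that, for every rational $t_1\in(0,\sigma]$ and large $n$,
\[
\Ent(H_{t_1+\sigma})-\Ent(H_{t_1})\le\delta'n^2 .
\]
The left side is the mean, over $z=H_{t_1+\sigma}$, of the relative entropy of the law of $H_{t_1}$ given $z$ with respect to $N(z,\sigma\,\mathrm{Id})$. For some $z$ this relative entropy is at most $2\delta'n^2$, and the conditional probability of $K(H_{t_1})$ is at least $1/2$. By \eqref{eq:ent}, the body $K=(K(H_{t_1})-z)/\sqrt\sigma$ has $\gamma(K)\ge e^{-5\delta'n^2}$. By \eqref{eq:polar} and Jensen's inequality, $\E h_K(\xi_t)\le Cn^2/\sqrt\sigma$ for all $t\ge t_1$.

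Put $r=C/(\delta'\sqrt\sigma)$, which does not depend on $t_1$, and $\theta_t=\xi_t/r+G$. Lemma \ref{lem:sant} applies to $\xi_t/r$ and $K$, with $\mathcal I\le6\delta'n^2$. Let $\cB_t$ be the spectral projection of $\nabla^2\Phi(\theta_t)$ onto $[0,\frac12]$. For small $\delta'$ it satisfies the hypotheses of Lemma \ref{lem:sub}.

The equation $\partial_tV_t=\frac12\Delta V_t-\frac12|\nabla V_t|^2$ and integration by parts give
\[
\frac d{dt}\E\Phi(\theta_t)=-\frac1{2r^2}\E\tr\big(\nabla^2\Phi(\theta_t)\cH_t^2\big)\le-\frac1{4r^2}\E\tr(\cB_t^\perp\cH_t^2).
\]
Also $0\le\E\Phi(\theta_t)-\E\Phi(G)\le\E h_K(\xi_t/r)\le n^2$. We may assume that $t_0\le\delta$. Integrating over $[t_1,t_0]$, we find $t$ in this interval with
\[
t\,\E\tr(\cB_t^\perp\cH_t^2)\le\frac{4r^2n^2}{\log(t_0/t_1)} .
\]
Now $0\preceq\cH_t\preceq1/t$ implies $\cH_t\preceq\frac2t\cB_t+2\cB_t^\perp\cH_t\cB_t^\perp$. Since $\tr\Pi_t\le Ctn^2$, Lemma \ref{lem:sub} and the Cauchy--Schwarz inequality give
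\[
\E\tr(\Pi_t\cH_t)\le2\eps n^2+\frac{Crn^2}{\sqrt{\log(t_0/t_1)}}.
\]
Take $t_1$ small and rename $\eps$.
\end{proof}

\section{Rotation invariance and the central limit theorem}

We use one more known fact \cite{Meckes}. Haar measure on a product of copies of $SO(k)$, or of $U(k)$, satisfies a logarithmic Sobolev inequality with constant $C/k$ in the Hilbert--Schmidt metric. In particular, a $1$-Lipschitz function exceeds its mean by $x$ with probability at most $e^{-ckx^2}$.

\begin{proof}[Proof of Theorem \ref{thm:haar}]
By Lemma \ref{lem:reduce}, a failure of the theorem gives uniformly admissible $1$-strongly log-concave matrices $H_n$, and lengths $k'=o(n)$, for which $W_2(U,UR_{k'})/\sqrt n$ stays away from zero. Their spectral measures are tight, and they are concentrated by the Poincar\'e inequality. So the assumptions of Sections 4 and 5 hold along a subsequence.

Fix a small $\eps$. We will find $\ell>0$ such that, for $k=\lceil\ell n\rceil$ and along a further subsequence,
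\begin{equation}\label{eq:goal}
W_1(U,UR_k)\le C\eps\sqrt n
\end{equation}
with an absolute constant $C$. This is a contradiction. Indeed, $R_kR_{k'}$ can be coupled with $R_k$ to within $o(\sqrt n)$, so $W_1(U,UR_{k'})\le2W_1(U,UR_k)+o(\sqrt n)$, and $W_2^2\le2\sqrt n\,W_1$.

Take $\cG$ from Lemma \ref{lem:frame}(a) with $\mu(\cG)\ge1-\eps^2$. Take $L$ from Lemma \ref{lem:frame}(b) with right side $\eps^3/4$. Let $\vartheta$ be small in terms of $\eps$, and put $\ell=2Lt/\vartheta$, where $t$ is chosen below. Call the block with indices near $[a\ell n,(a+1)\ell n]$ \emph{regular} if it is full and $[a\ell,(a+1)\ell]$ contains $\mathsf F(E_a)$ for some $E_a\in\cG$. For small $t$, at most $2\eps^2n$ indices lie outside regular blocks.

By Lemma \ref{lem:frame}(a) there are $D_1,D$, independent of small $t$, such that the following hold with probability tending to one.
\begin{itemize}
\item The eigenvalues of $H_t$ in the regular block $a$ lie within $D_1t$ of $E_a$.
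\item All pairs of eigenvalues within $2D_1t$ of $E_a$ are kept by $\Pi_t$.
\item Each eigenvalue is within $2D_1t$ of at most $D$ of the points $E_a$.
\end{itemize}
Call this event $\mathcal E$; it depends only on the eigenvalues $\lambda^t$. Apply Proposition \ref{prop:flat} with this $D$, a small $\eps'$ and a small $t_0$. Pass to a subsequence along which the resulting times converge to some $t>0$. We use this limit to define $\ell$, and suppress the dependence of the time on $n$.

\emph{Step 1: rotations almost preserve the law of $H_t$.} Given $\lambda^t$, the eigenbasis $U^t$ has density proportional to $e^{-V_t}$ with respect to Haar measure. For $i<j$, let $\partial$ be the derivative along the rotation of columns $i,j$ generated by $zE_{ij}-\bar zE_{ji}$. Here $E_{ij}$ are the matrix units, and $z=1$, or $z\in\{1,\ii\}$ in the complex case. Drop the superscript $t$ for the moment. Put $e=(zu_iu_j^*+\bar zu_ju_i^*)/\sqrt{2n}$, a unit vector of $\cV$, and $\xi(i)=u_i^*\xi_tu_i$. Integration by parts on the group gives
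\begin{equation}\label{eq:ward}
\begin{split}
\E[(\partial V_t)^2\mid\lambda]&=\E[\partial^2V_t\mid\lambda]\\
&=2n\,\E\big[(\lambda_j-\lambda_i)^2\ip e{\cH_te}-(\lambda_j-\lambda_i)(\xi(j)-\xi(i))\ \big|\ \lambda\big].
\end{split}
\end{equation}
Let $0\le\omega_a\le1$ be smooth, equal to $1$ within $D_1t$ of $E_a$ and to $0$ beyond $2D_1t$. Multiply \eqref{eq:ward} by $\omega_a(\lambda_i)\omega_a(\lambda_j)$, sum over $z$, $i<j$ and regular $a$, and take expectations. In this step, constants may depend on $\eps$ but not on $\eps'$ or $t$. By Proposition \ref{prop:flat}, the Hessian terms contribute at most $C\eps't^2n^3$.

For the other terms, put $f_a(x)=\omega_a(x)\int(x-y)\omega_a(y)\,d\mu_t(y)$. Using $\E|\xi_t|^2\le d/t$, the convergence of the spectral measure, and integration by parts in $\cV$, we find
\begin{align*}
\E\sum_{i<j}\omega_a(\lambda_i)\omega_a(\lambda_j)(\lambda_j-\lambda_i)(\xi(j)-\xi(i))
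&=\E\ip{\xi_t}{f_a(H_t)}+o(n^2)\\
&=\beta\,\E\sum_{i<j}f_a[\lambda_i,\lambda_j]+o(n^2)\\
&=-\beta n^2\int f_a\re m_t\,d\mu_t+o(n^2).
\end{align*}
Now $\int f_a\,d\mu_t=0$ and $\int|f_a|\,d\mu_t\le Ct^3$. By Lemma \ref{lem:frame}(a), $m_t$ is within $\eps'$ of a constant on the support of $f_a$ when $t_0$ is small. There are $O(1/t)$ blocks, so these terms also contribute at most $C\eps't^2n^3$.

Let $R$ be Haar distributed on the product of the groups $SO(k)$, or $U(k)$, over the regular blocks, and equal to the identity elsewhere. The density of $U^t$ is constant along diagonal phases. So on $\mathcal E$ we have bounded its Fisher information along this group by $C\eps't^2n^3\le C\eps'k^2n$. The logarithmic Sobolev inequality on each coset gives
\begin{equation}\label{eq:kl}
\E\big[\mathbf 1_{\mathcal E}\KL(U^t\,\|\,U^tR\mid\lambda^t)\big]\le C\eps'kn .
\end{equation}

\emph{Step 2: no change of basis on a finer scale creates a bias.} Let $\Psi$ be a $1$-Lipschitz function of the basis, and $\bar\Psi(U)=\E[\Psi(UR_k)\mid U]$. Let $\mathcal O$ consist of the block-diagonal orthogonal (unitary) matrices within Hilbert--Schmidt distance $\eps\sqrt n$ of a matrix supported on $|i-j|\le\vartheta k$. The set $\mathcal O$ has a $3\eps\sqrt n$-net of size $(C/\eps)^{C\vartheta kn}$.

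For fixed $U'$ and $O\in\mathcal O$, the mean of $\Psi(U'RO)$ is at most $\bar\Psi(U')+C\eps\sqrt n$. The error accounts for the irregular blocks and, in the real case, for one sign per block. A further excess of $\eps\sqrt n$ has probability at most $e^{-c\eps^2kn}$. For small $\vartheta$ this bound survives a union bound over the net, with a smaller $c$. Since $\bar\Psi(U'R)=\bar\Psi(U')$, we conclude from \eqref{eq:ent} and \eqref{eq:kl}, with $\eps'$ small, that
\begin{equation}\label{eq:sup}
\bp\Big(\sup_{O\in\mathcal O}\Psi(U^tO)>\bar\Psi(U^t)+C\eps\sqrt n\Big)\le\eps .
\end{equation}

\emph{Step 3: returning to $H$.} Let $M=(U^t)^*U$. Let $M'$ keep those entries of $M$ with $|i-j|\le\vartheta k$ and with $i,j$ in the same block. By Lemma \ref{lem:frame}(b), for $\vartheta\le\eps^2/10$ we have $\|M-M'\|_{HS}\le\eps\sqrt n$ with probability at least $1-\eps$. A block-diagonal polar factor $O$ of $M'$ is a nearest orthogonal (unitary) matrix to $M'$. So on this event $O\in\mathcal O$ and $\|U-U^tO\|_{HS}\le2\eps\sqrt n$. Outside the event in \eqref{eq:sup},
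\[
\Psi(U)\le\bar\Psi(U^t)+C\eps\sqrt n=\bar\Psi(U^tO)+C\eps\sqrt n\le\bar\Psi(U)+C'\eps\sqrt n .
\]
The oscillation of $\Psi$ is at most $2\sqrt n$. Taking expectations and using Kantorovich duality gives \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clt} and Corollary \ref{cor}]
Let $H=A/\sqrt n$ in case (S), and $H=(A^\top A/n)^{1/2}$ in case (R). For Lipschitz $f$, the map $A\mapsto f(H)$ is $C_f/\sqrt n$-Lipschitz in the Hilbert--Schmidt norms. By Theorem \ref{thm:tools} the spectral measure is concentrated. Arguing along subsequences, we may assume that it converges in probability to a measure $\mu$. By Theorem \ref{thm:ac}, $\mu$ has no atoms.

Take $k=\lfloor cn\rfloor$ from Theorem \ref{thm:haar}, with $c\le\eps$, and let $J$ be a full block. For $i\in J$, the $i$th column of $UR_k$ is uniform on the unit sphere of the range of $P_J$. It is therefore within $o(1)$ of $P_Jg/\sqrt k$ in $W_2$, where $g$ is a standard Gaussian vector of $\F^n$. Since $\mu$ has no atoms, there is a fixed Lipschitz function $f$, bounded above and away from zero, such that $\E\|P_J-f(H)\|_{HS}^2\le\eps k$ for large $n$.

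Put $x=f(H)g$, $M=f(H)^2$ and $\Sigma=\E M$. Then $\E[M\mid x]$ is a Stein kernel of $x$. For a centered vector with Stein kernel $\tau$, the squared $W_2$ distance to the standard Gaussian is at most $\E\|\tau-I\|_{HS}^2$ \cite[Proposition 3.1]{LNP}. Applying this to $\Sigma^{-1/2}x$ gives, with constants depending on $f$,
\[
W_2^2\big(x,N(0,\Sigma)\big)\le C\,\E\|\E[M\mid x]-\Sigma\|_{HS}^2 .
\]
Let $\theta$ be $\sqrt t\,A$ plus an independent standard Gaussian vector in the space where $A$ is isotropic. Given $\theta$, the matrix $A$ is $t$-strongly log-concave, and $I(x;A\mid\theta)\le Cn$. By \eqref{eq:tal},
\[
\E\|\E[M\mid x,\theta]-\E[M\mid\theta]\|_{HS}^2\le C/t .
\]
For any $\psi\in L^2$, Theorem \ref{thm:tools} and Gaussian integration by parts give $\Var\E[\psi(\theta)\mid A]\le Ct\Var\psi(\theta)$. By duality, the same holds with $A$ and $\theta$ exchanged. Applying it to each entry of $M$ gives $\E\|\E[M\mid\theta]-\Sigma\|_{HS}^2\le Ctn$. With $t=n^{-1/2}$ we obtain $W_2^2(x,N(0,\Sigma))\le C\sqrt n=o(k)$.

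We have found centered Gaussian vectors $g_i'$, with covariance of operator norm $O(1/n)$, such that $\frac1n\sum W_2^2(u_i,g_i')\le C\eps$ with an absolute constant $C$. (Take $g_i'=0$ in the incomplete block.) Replacing a coupling by the Gaussian coupling with the same second moments shows that $W_2(g_i,g_i')\le W_2(u_i,g_i')$. This proves Theorem \ref{thm:clt}.

The Gaussian Poincar\'e inequality gives $\Var\Psi_i(u_i)\le2W_2^2(u_i,g_i')+O(1/n)$, which is the first part of Corollary \ref{cor}. For the second part, a uniform unit vector $y$ in a $k$-dimensional subspace has $\E\sum_j|y(j)|^4\le3/k$. By the Cauchy--Schwarz inequality, its largest mass on $\delta n$ coordinates has mean at most $\sqrt{3\delta n/k}$. Theorem \ref{thm:haar} transfers this bound to the $u_i$, and it remains to take $\delta$ small.
\end{proof}

\end{document}
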